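\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\LC}{\mathcal{L}^n}
\newcommand{\vol}{\mathrm{Vol}_n}
\newcommand{\Yc}{\mathsf{C}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Reverse Young's Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Young's inequality, Berwald's inequality, log-concave functions, covariogram, radial mean bodies}
\subjclass{52A40, 26D15; 42A85}

\begin{abstract}
We reverse Young's convolution inequality for log-concave functions, in every dimension and for all exponents. For suitably matched functions, the sharp constant in the reverse direction is the square of the constant of Beckner and Brascamp--Lieb, and the extremizers are the exponential functions on simplicial cones. For even functions we prove a stronger, trilinear inequality with the same constant, whose extremizers are the indicators of parallelotopes. As applications, we obtain a sharp reverse Hausdorff--Young inequality in $L^4$, a sharp reverse Riesz inequality for convex bodies, and sharp inequalities for the radial mean bodies of symmetric convex bodies.
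\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A \emph{convex body} is a compact convex subset $K$ of $\R^n$ with non-empty interior. We write $\vol(K)$ for its volume, $h_K$ for its support function and $DK=K-K$ for its difference body. We call $K$ \emph{symmetric} if $K=-K$; it is then the unit ball of a norm $\|\cdot\|_K$.

Let $\LC$ be the class of upper semi-continuous, log-concave functions $f:\R^n\to[0,\infty)$ with $0<\int f<\infty$. Such a function attains its maximum and is continuous in the interior of its support, and two of them that agree almost everywhere are equal. We set $\check f(x)=f(-x)$. A \emph{simplicial exponential} is a positive multiple of $e^{-(x_1+\dots+x_n)}\chi_{[0,\infty)^n}(x)$ composed with an invertible affine map.

The covariogram $g_K=\chi_K*\chi_{-K}$ is $1/n$-concave. The moment inequalities of Berwald and Borell \cite{Ber,Bor} therefore give
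\begin{equation}\label{e:ber}
\int_{\R^n} g_K(x)^r\,dx\ \ge\ \binom{2n}{n}\binom{n+nr}{n}^{-1}\vol(K)^{r+1},\qquad r>1,
\end{equation}
and the opposite inequality for $0<r<1$. The limit $r\to0$ is the Rogers--Shephard inequality \cite{RS}, and the limit $r\to\infty$ is Zhang's inequality \cite{Zh}. Gardner and Zhang \cite{GZ} connected these two inequalities through radial mean bodies, and Langharst and Putterman \cite{LP} extended that theory to measures. Since \eqref{e:ber} bounds a norm of a convolution from below, it is a reverse form of Young's inequality for one particular pair of functions. Our goal is to find the general form.

We first recall the forward direction. For $t\in(0,\infty)\setminus\{1\}$, set $t'=t/(t-1)$ and $C_t^2=t^{1/t}/|t'|^{1/t'}$. Let $p,q,r$ lie all in $(1,\infty)$ or all in $(0,1)$, with
\begin{equation}\label{e:exp}
\frac1p+\frac1q=1+\frac1r,\qquad\text{and set}\qquad \Yc=\frac{C_pC_q}{C_r}.
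\end{equation}
Beckner \cite{Bec} and Brascamp and Lieb \cite{BL} proved that, for exponents larger than $1$ and non-negative $F$ and $G$,
\begin{equation}\label{e:young}
\|F*G\|_r\le \Yc^n\,\|F\|_p\|G\|_q .
\end{equation}
For exponents smaller than $1$ the opposite inequality holds \cite{BL}. Gaussians are extremal in both cases.

A reverse inequality must take into account how well $F$ and $G$ are matched. Otherwise the ratio of the two sides of \eqref{e:young} can be arbitrarily small. For $f,g\in\LC$ and $\theta\in(0,1)$, define
\[
f_p(x)=f\big(p|p'|\,x\big)^{1/p},\qquad A_\theta(f,g)=\frac{\int f^\theta g^{1-\theta}}{\left(\int f\right)^\theta\left(\int g\right)^{1-\theta}} .
\]
The Hellinger affinity $A_\theta$ is at most $1$, and $A_\theta(f,f)=1$. Every pair $F,G\in\LC$ can be written as $F=f_p$, $G=\check g_q$, so our first main result applies to all pairs of log-concave functions.

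\begin{theorem}[The Reverse Young Inequality]\label{t:main}
Let $p,q,r$ be as in \eqref{e:exp}, let $\theta=r'/q'$, and let $f,g\in\LC$ satisfy $A_\theta(f,g)>0$.
\begin{enumerate}
\item If $p,q,r>1$, then
\[
\|f_p*\check g_q\|_r\ \ge\ \Yc^{2n}\,A_\theta(f,g)^{1/r'}\,\|f_p\|_p\,\|g_q\|_q .
\]
\item If $p,q,r<1$, then the opposite inequality holds.
\end{enumerate}
When $f=g$, equality holds if, and only if, $f$ is a simplicial exponential.
\end{theorem}

Thus, for $f=g$, the Young ratio always lies between $\Yc^n$ and $\Yc^{2n}$. The case $p=q$ is especially simple. We use the normalization $\widehat F(\xi)=\int F(x)e^{-2\pi i\langle x,\xi\rangle}dx$.

\begin{corollary}[Autocorrelations and the Fourier transform]\label{c:hy}
Let $F\in\LC$, $r>1$ and $p=2r/(r+1)$. Then
\[
\left(\frac{4r^r}{(r+1)^{r+1}}\right)^{n}\le\frac{\|F*\check F\|_r^r}{\|F\|_p^{2r}}\le\left(\frac{4r^r}{(r+1)^{r+1}}\right)^{n/2}.
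\]
In particular,
\[
\left(\tfrac{16}{27}\right)^{n/4}\|F\|_{4/3}\le\|\widehat F\|_4\le\left(\tfrac{16}{27}\right)^{n/8}\|F\|_{4/3}.
\]
The lower bounds are attained precisely by the simplicial exponentials.
\end{corollary}

The upper bounds here are classical. Let us compare the lower bounds with earlier work.

Reverse convolution inequalities with unspecified constants $c^n$ go back to Milman's reverse Brunn--Minkowski inequality and to its extensions by Klartag and Milman \cite{KM} and by Bobkov and Madiman \cite{BM}. The limit $r\to0$ of Theorem~\ref{t:main} corresponds to the functional Rogers--Shephard inequalities of Colesanti \cite{Col} and of \cite{AEFO,AGJV}. Our proof, like theirs, compares every fiber of the convolution with a central one. Melbourne and Tkocz \cite{MT} obtained sharp comparisons between the R\'enyi entropies, of order at least $2$, of a log-concave vector and its symmetrization. In the inverse Brascamp--Lieb inequality of Nakamura and Tsuji \cite{NT}, the functions vary independently and Gaussians remain extremal. To our knowledge, the sharp reverse form of \eqref{e:young} was not known.

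Simplicial exponentials are far from even, and it is natural to ask what symmetry adds. Our second main result says that, for even $f$, the convolution can be tested against a power of $f$ itself. The constant is unchanged, but the extremizers are different.

\begin{theorem}[The Reverse Young Inequality for even functions]\label{t:even}
Let $p,q,r>1$ be as in \eqref{e:exp} and let $f\in\LC$ be even. Then
\[
\int_{\R^n}(f_p*f_q)\,f_{r'}\ \ge\ \Yc^{2n}\,\|f_p\|_p\,\|f_q\|_q\,\|f_{r'}\|_{r'} .
\]
Equality holds if, and only if, $f$ is a multiple of the indicator of a parallelotope.
\end{theorem}

For instance, every even $F\in\LC$ satisfies
\[
\left(\tfrac34\right)^{n}\|F\|_{3/2}^3\le\iint F(x)F(y)F(x+y)\,dx\,dy\le\left(\tfrac34\right)^{n/2}\|F\|_{3/2}^3 ,
\]
and both bounds are attained. By H\"older's inequality, Theorem~\ref{t:even} implies the first part of Theorem~\ref{t:main} for even $f=g$.

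Each of the two theorems has a sharp counterpart for arbitrary convex bodies. The first extends \eqref{e:ber} to two different dilates. Below, $B$ is the Beta function.

\begin{theorem}[The Berwald Inequality for cross covariograms]\label{t:simplex}
Let $K$ be a convex body, $a\ge b>0$ and $r>1$. Then
\[
\int_{\R^n}\vol\big(aK\cap(x+bK)\big)^r dx\ \ge\ \frac{\vol(K)^{r+1}}{B(n+1,nr-n)}\int_0^b t^{nr-n-1}(a-t)^n(b-t)^n\,dt .
\]
Equality holds if, and only if, $K$ is a simplex.
\end{theorem}

At the other endpoint $r=0$, simplices maximize $\vol(aK-bK)/\vol(K)$. This follows from Godbersen's conjecture, recently proved by Kotrbat\'y and Mouamine \cite{KoM}.

The second counterpart reverses Riesz's rearrangement inequality \cite{Ri}.

\begin{theorem}[The Reverse Riesz Inequality]\label{t:riesz}
Let $K$ be a convex body and $a,b,c>0$. Then
\[
\iint\chi_{(a+c)K}(x)\,\chi_{(b+c)K}(y)\,\chi_{aK-bK}(x-y)\,dx\,dy\ \ge\ (ab+bc+ca)^n\,\vol(K)^2 .
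\]
Equality holds if, and only if, $K$ is a parallelotope.
\end{theorem}

Taking $a=b=t$ and $c=1-t$ shows that two random points are stochastically farthest apart in a cube.

\begin{corollary}[Distances between random points]\label{c:dist}
Let $X$ and $Y$ be independent and uniformly distributed in a convex body $K$. For $0<t<1$,
\[
\mathbb P\big(\|X-Y\|_{DK}\le t\big)\ge(2t-t^2)^n ,
\]
with equality if, and only if, $K$ is a parallelotope. In particular, if $K$ is symmetric, then $\mathbb P(X+Y\in K)\ge(3/4)^n$.
\end{corollary}

For the last probability, Arias-de-Reyna, Ball and Villa \cite{ABV} proved the upper bound $(3/4)^{n/2}$. The pointwise estimate on $g_K$ behind \eqref{e:ber} gives only the lower bound $(1/2+o(1))^n$.

We point out two things that we do not prove. First, for $F*F$ in place of $F*\check F$, Corollary~\ref{c:hy} gives the sharp bound only at $r=2$, by Plancherel's theorem. The case $r=\infty$ would determine the exponential rate of the K\"ovner--Besicovitch measure of symmetry. Second, we do not determine the best constant in Corollary~\ref{c:hy} within the class of even functions.

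The paper is organized as follows. Section~\ref{s:young} contains the proofs of the inequalities for functions and an application to log-concave measures. Section~\ref{s:geom} treats convex bodies and ends with sharp inequalities for radial mean bodies and fractional perimeters.

\section{Reverse Forms of Young's Inequality}\label{s:young}
We will use the Pr\'ekopa--Leindler inequality together with Dubuc's equality conditions \cite{Du}. Let $\lambda\in(0,1)$, and suppose that non-negative measurable functions satisfy $w((1-\lambda)x+\lambda y)\ge u(x)^{1-\lambda}v(y)^\lambda$ for all $x,y\in\R^n$. Then
\[
\int w\ge\Big(\int u\Big)^{1-\lambda}\Big(\int v\Big)^\lambda .
\]
If equality holds and $u,v\in\LC$, then $v$ is a multiple of a translate of $u$.

Theorem~\ref{t:main} will follow from a monotonicity statement in the style of Berwald's inequality, in which the dilations and the powers vary together. Fix $\theta_1,\theta_2>0$ with $\theta_1+\theta_2=1$, and fix $f=e^{-\varphi}$ and $g=e^{-\psi}$ in $\LC$. For $\tau\ge0$, set $\alpha_j=\alpha_j(\tau)=1-\tau+\tau/\theta_j\ge1$, and define
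\[
U(x,z,\tau)=\theta_1\alpha_1\,\varphi\Big(\frac x{\alpha_1}\Big)+\theta_2\alpha_2\,\psi\Big(\frac{x-z}{\alpha_2}\Big),\qquad I(z,\tau)=\int_{\R^n}e^{-U(x,z,\tau)}dx .
\]
Note that $I(0,0)=\int f^{\theta_1}g^{\theta_2}$. We assume that this number is positive.

\begin{lemma}[A Berwald-type monotonicity]\label{l:mono}
The function
\[
\Psi(\tau)=\int_{\R^n}\left(\frac{I(\tau z,\tau)}{I(0,0)}\right)^{1/\tau}dz
\]
is non-increasing on $(0,\infty)$. Suppose that $f=g$. If $f$ is a simplicial exponential, then $\Psi$ is constant. Conversely, if $\Psi(\tau_0)=\Psi(\tau)<\infty$ for some $0<\tau_0<\tau$, then $f$ is a simplicial exponential.
\end{lemma}

\begin{proof}
The function $(x,\alpha)\mapsto\alpha\varphi(x/\alpha)$ is convex, and $\alpha_1,\alpha_2$ are affine in $\tau$. Hence $U$ is jointly convex. For $0<\tau_0<\tau$, the Pr\'ekopa--Leindler inequality in the variable $x$ gives
\begin{equation}\label{e:fiber}
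I(\tau_0z,\tau_0)\ge I(0,0)^{1-\tau_0/\tau}\,I(\tau z,\tau)^{\tau_0/\tau}.
\end{equation}
Thus the integrand of $\Psi$ is non-increasing in $\tau$ for each $z$.

Now let $f=g$. Whether $\Psi(\tau_0)=\Psi(\tau)$ is unaffected by affine changes of variables and by multiplying $f$ by a constant. If $f(x)=e^{-\sum x_i}\chi_{[0,\infty)^n}(x)$, direct integration gives
\[
I(\tau z,\tau)=\exp\Big(-\tau\sum_i\big(\theta_1(z_i)_++\theta_2(z_i)_-\big)\Big),
\]
so $\Psi$ is constant.

Conversely, suppose that $\Psi(\tau_0)=\Psi(\tau)<\infty$. Normalize so that $\varphi\ge\varphi(0)=0$. Let $V=\{\varphi<\infty\}$, $\alpha_j=\alpha_j(\tau)$ and $\alpha=\min(\alpha_1,\alpha_2)>1$.

Equality holds in \eqref{e:fiber} for almost every $z$. Both sides are log-concave in $z$, so equality holds on the whole interior of the support of the right-hand side. By Dubuc's theorem, for every $z\in\operatorname{int}(\alpha_1V-\alpha_2V)$ there are $k\in\R$ and $v\in\R^n$ such that
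\begin{equation}\label{e:rigid}
\theta_1\alpha_1\,\varphi\Big(\frac x{\alpha_1}\Big)+\theta_2\alpha_2\,\varphi\Big(\frac{x-z}{\alpha_2}\Big)=k+\varphi(x-v)\qquad\text{for all }x\in\R^n .
\end{equation}

We first show that \eqref{e:rigid} holds for every $z\in\R^n$. Take $y\in\operatorname{int}V$ and $z=(\alpha_1-\alpha_2)y$. The left-hand side is then finite exactly on $\alpha_1y+\alpha(V-y)$, so $\alpha V$ is a translate of $V$. Hence $\overline V$ is invariant under a homothety of ratio $\alpha\ne1$, and is therefore a translate of a convex cone. It follows that $\alpha_1V-\alpha_2V=\R^n$.

Next, we show that $\varphi$ is sublinear. Take $z=0$. Comparing minima gives $k=0$, so $\int e^{-U(x,0,\tau)}dx=\int f$. By convexity $\alpha_j\varphi(x/\alpha_j)\le\varphi(x)$, so $U(\cdot,0,\tau)\le\varphi$. Consequently $U(\cdot,0,\tau)=\varphi$. This forces $\alpha V=V$, and it forces $\varphi$ to be linear on $[0,x]$ for every $x\in V$. So $V$ is a convex cone and $\varphi$ is sublinear. Since $f$ is integrable, $\varphi>0$ away from the origin.

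Equation \eqref{e:rigid} now reads
\[
\theta_1\varphi(x)+\theta_2\varphi(x-z)=k+\varphi(x-v).
\]
Comparing domains gives $V\cap(V+z)=V+v$, and taking $x=v$ gives $k=\theta_1\varphi(v)+\theta_2\varphi(v-z)$. Take $x=w+v$ with $w\in V$. Subadditivity then forces
\begin{equation}\label{e:add}
\varphi(w+v)=\varphi(w)+\varphi(v),\qquad\varphi(w+v-z)=\varphi(w)+\varphi(v-z).
\end{equation}
If $z\in V$, then $z\in V\cap(V+z)$, so $z-v\in V$. The second identity in \eqref{e:add} with $w=z-v$ shows that $v=z$. The first identity then says that $\varphi$ is additive on $V$, so $\varphi$ is the restriction to $V$ of a linear functional.

The cone $V$ is closed because $\varphi$ is lower semi-continuous, and it contains no line because $\varphi$ is positive. Since every $V\cap(V+z)$ is a translate of $V$, the order defined by $V$ makes $\R^n$ a vector lattice. By Yudin's theorem \cite{AT}, a closed cone with this property is generated by a basis of $\R^n$. Hence $f$ is a simplicial exponential.
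\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The relation \eqref{e:exp} is equivalent to $1/p'+1/q'=1/r'$. We may thus apply Lemma~\ref{l:mono} with $\theta_1=r'/q'$ and $\theta_2=r'/p'$.

At $\tau=1$ we have $\theta_j\alpha_j=1$, so Fubini's theorem gives
\[
\Psi(1)=\frac{\int f\int g}{(\theta_1\theta_2)^n\,I(0,0)} .
\]
At $\tau=1/r$ we have $\alpha_1=1/(p\theta_1)$ and $\alpha_2=1/(q\theta_2)$. Put
\[
F(x)=f(p\theta_1x)^{1/p},\qquad G(x)=g(q\theta_2x)^{1/q}.
\]
Then $I(\cdot,1/r)=F*\check G$, and so $\Psi(1/r)=r^n\|F*\check G\|_r^r/I(0,0)^r$. For $r>1$, the inequality $\Psi(1/r)\ge\Psi(1)$ becomes
\[
\|F*\check G\|_r\ge(r\theta_1\theta_2)^{-n/r}\Big(\int f\int g\Big)^{1/r}I(0,0)^{1/r'},
\]
and for $r<1$ we get the opposite inequality.

Now insert
\[
I(0,0)=A_\theta(f,g)\Big(\int f\Big)^{\theta_1}\Big(\int g\Big)^{\theta_2},\qquad \int f=(p\theta_1)^n\|F\|_p^p,\qquad\int g=(q\theta_2)^n\|G\|_q^q .
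\]
Since $1/r+1/q'=1/p$ and $1/r+1/p'=1/q$, the right-hand side equals $A_\theta(f,g)^{1/r'}\|F\|_p\|G\|_q$ times the $n$th power of
\[
\frac{p^{1/p}q^{1/q}}{r^{1/r}}\,\theta_1^{1/q'}\theta_2^{1/p'}=\frac{p^{1/p}q^{1/q}}{r^{1/r}}\cdot\frac{|r'|^{1/r'}}{|p'|^{1/p'}|q'|^{1/q'}}=\Yc^2 .
\]
Finally, $f_p(x)=F(Tx)$ and $g_q(x)=G(Tx)$ with the same $T=|p'q'/r'|$. By \eqref{e:exp}, a common dilation does not change the Young ratio. The equality conditions are those of Lemma~\ref{l:mono}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:hy}]
Write $F=f_p$, and apply Theorem~\ref{t:main} and \eqref{e:young} with $q=p$. A computation gives $\Yc^{2r}=4r^r/(r+1)^{r+1}$. For $r=2$, use $\|F*\check F\|_2=\|\widehat F\|_4^2$.
\end{proof}

We turn to Theorem~\ref{t:even}. Here each fiber of a convolution is compared with its own re\-flec\-tion. Applying the Pr\'ekopa--Leindler inequality on the fibers $\{x+y=s\}$ is a known device, usually attributed to K. Ball; related arguments appear in \cite{SSZ,NT}. What we add is that the resulting points obey a third linear constraint, and that keeping this constraint loses nothing for cubes.

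\begin{lemma}[A localized Pr\'ekopa--Leindler inequality]\label{l:local}
Let $F,G\in\LC$ and $\lambda\in(0,1)$. Let $H$ be a log-concave function on $\R^n\times\R^n$ such that, whenever $x+y=x'+y'$,
\begin{equation}\label{e:hyp}
H\big((1-\lambda)x+\lambda y',\,(1-\lambda)y+\lambda x'\big)\ge\big(F(x)G(y)\big)^{1-\lambda}\big(F(x')G(y')\big)^{\lambda}.
\end{equation}
Then $\iint H\ge\int F\int G$.

Set $\Phi_s(u)=F(u)G(s-u)$ and $H_s(u)=H(u,s-u)$. If equality holds, then for every $s$ in the interior of the support of $F*G$ we have $\int H_s=\int\Phi_s$, and $\Phi_s$ is symmetric about some point.
\end{lemma}

\begin{proof}
For fixed $s$, the hypothesis says that
\[
H_s\big((1-\lambda)x+\lambda y'\big)\ge\Phi_s(x)^{1-\lambda}\,\Phi_s(s-y')^\lambda .
\]
Hence $\int H_s\ge\int\Phi_s$, and we integrate in $s$.

If equality holds, then $\int H_s=\int\Phi_s$ for almost every $s$. Both sides are log-concave in $s$, so they agree throughout the interior of the support. By Dubuc's theorem, $\Phi_s(s-\cdot)$ is then a translate of $\Phi_s$.
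\end{proof}

\begin{proposition}\label{p:tri}
Let $a,b,c>0$, $\sigma=ab+bc+ca$ and $\lambda=b/(a+b)$. Let $f,\omega\in\LC$ satisfy $\omega((1-\lambda)x-\lambda x')\ge f(x)^{1-\lambda}f(x')^\lambda$ for all $x,x'$. Then
\[
\iint f\Big(\frac x{a+c}\Big)^{\frac{b(a+c)}\sigma}f\Big(\frac y{b+c}\Big)^{\frac{a(b+c)}\sigma}\omega\Big(\frac{x-y}{a+b}\Big)^{\frac{c(a+b)}\sigma}dx\,dy\ \ge\ \sigma^n\Big(\int f\Big)^2 .
\]
\end{proposition}

\begin{proof}
Set
\[
\alpha=a+b,\qquad\beta=\frac{\sigma(a+b)}{ab}>\alpha,\qquad\gamma_1=(1-\lambda)\alpha+\lambda\beta,\qquad\gamma_2=\lambda\alpha+(1-\lambda)\beta .
\]
We apply Lemma~\ref{l:local} to $F=f(\cdot/\alpha)$, $G=f(\cdot/\beta)$ and
\begin{equation}\label{e:H}
H(u,w)=f\Big(\frac u{\gamma_1}\Big)^{\gamma_1/\beta}f\Big(\frac w{\gamma_2}\Big)^{\gamma_2/\beta}\omega\Big(\frac{(1-\lambda)u-\lambda w}{\alpha}\Big)^{1-\alpha/\beta}.
\end{equation}

Suppose $x+y=x'+y'$, and let $u=(1-\lambda)x+\lambda y'$ and $w=(1-\lambda)y+\lambda x'$. Since $y'-y=x-x'$, we have
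\[
(1-\lambda)u-\lambda w=(1-\lambda)x-\lambda x'.
\]
This is the third constraint. By log-concavity and the hypothesis on $\omega$, the three factors in \eqref{e:H} are at least, respectively,
\[
F(x)^{(1-\lambda)\alpha/\beta}G(y')^{\lambda},\qquad F(x')^{\lambda\alpha/\beta}G(y)^{1-\lambda},\qquad\big(F(x)^{1-\lambda}F(x')^\lambda\big)^{1-\alpha/\beta}.
\]
Their product is the right-hand side of \eqref{e:hyp}. Hence $\iint H\ge(\alpha\beta)^n(\int f)^2$.

To finish, change variables to $(1-\lambda)u$ and $\lambda w$, and use the identities
\[
(1-\lambda)\gamma_1=a+c,\qquad\lambda\gamma_2=b+c,\qquad\lambda(1-\lambda)\alpha\beta=\sigma,
\]
together with $\gamma_1/\beta=b(a+c)/\sigma$, $\gamma_2/\beta=a(b+c)/\sigma$ and $1-\alpha/\beta=c(a+b)/\sigma$.
\end{proof}

For the equality conditions we need a characterization of parallelotopes. It is a special case of a theorem of Soltan \cite{So}, and we include a short proof. A boundary point of $K$ is \emph{regular} if it has a unique outer unit normal, which we then call a \emph{regular normal}. Recall that $K$ is the intersection of its supporting half-spaces with regular normals \cite[Section 2.2]{Sch}.

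\begin{lemma}\label{l:par}
Let $K$ be a convex body and $0<\alpha<\beta$. Suppose that $K_s=\alpha K\cap(s-\beta K)$ has a center of symmetry for every $s\in\operatorname{int}((\alpha+\beta)K)$. Then $K$ is a parallelotope.
\end{lemma}

\begin{proof}
We may assume $n\ge2$. By Fubini's theorem, for almost every $s$ the boundaries of $\alpha K$ and $s-\beta K$ meet in a set of $(n-1)$-dimensional measure zero. A second application of Fubini's theorem gives, for the surface area measures,
\[
\int S_{K_s}\,ds=\vol(\beta K)\,S_{\alpha K}+\vol(\alpha K)\,S_{-\beta K}=(\alpha\beta)^{n-1}\vol(K)\,(\beta S_K+\alpha S_{-K}).
\]
The left-hand side is an even measure and $\alpha\ne\beta$, so $S_K=S_{-K}$. By Minkowski's uniqueness theorem, we may translate $K$ so that $K=-K$.

Let $e$ be a regular point with normal $\nu$. For small $\varepsilon>0$, take $s=(\beta-\alpha+\varepsilon)e$, and let $m$ be the center of $K_s$. Then
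\[
2\langle m,u\rangle=h_{K_s}(u)-h_{K_s}(-u)\qquad\text{for all }u .
\]

Let $y$ be a regular point with normal $u\ne-\nu$. The point $(1-\alpha/\beta)e+(\alpha/\beta)(-y)$ is interior to $K$, because otherwise $e$ and $-y$ would share a supporting hyperplane. Thus $\alpha y\in K_s$ for small $\varepsilon$, and so $h_{K_s}(u)=\alpha h_K(u)$.

Given finitely many regular normals $u\ne\pm\nu$, we apply this to $u$ and $-u$ and find that $\langle m,u\rangle=0$ for all of them once $\varepsilon$ is small. On the other hand, $h_{K_s}(\nu)=\alpha h_K(\nu)$ and $h_{K_s}(-\nu)\le(\alpha-\varepsilon)h_K(\nu)$, so $\langle m,\nu\rangle>0$.

Therefore $\nu$ is not a linear combination of the regular normals other than $\pm\nu$. It follows that $K$ has at most $n$ pairs of regular normals, so it is a parallelotope.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:even}]
Let $d_1=1/p'$, $d_2=1/q'$ and $d_3=1/r$, so that $d_1+d_2+d_3=1$. Since $f$ is even, Proposition~\ref{p:tri} applies with $\omega=f$. Choose $a=d_1d_3$, $b=d_2d_3$ and $c=d_1d_2$. Then $\sigma=d_1d_2d_3$, the three dilation factors are $d_j(1-d_j)$, and the three powers are $1-d_j$. We obtain
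\[
\int(f_p*f_q)f_{r'}\ge(d_1d_2d_3)^n\Big(\int f\Big)^2 .
\]
This is the claimed inequality, because
\[
\|f_p\|_p\|f_q\|_q\|f_{r'}\|_{r'}=\prod_{j=1}^3\big(d_j(1-d_j)\big)^{n(1-d_j)}\Big(\int f\Big)^2,\qquad\Yc^2=\prod_{j=1}^3\frac{d_j^{\,d_j}}{(1-d_j)^{1-d_j}} .
\]

For the indicator of $[-\frac12,\frac12]^n$, the integral in Proposition~\ref{p:tri} is the $n$th power of the area of the hexagon
\[
\{2|x|\le a+c,\ \ 2|y|\le b+c,\ \ 2|x-y|\le a+b\}.
\]
This area is $(a+c)(b+c)-c^2=\sigma$. By linear invariance, symmetric parallelotopes give equality.

Conversely, assume equality. Keep the notation of the proof of Proposition~\ref{p:tri}, write $f=e^{-\varphi}$, and let $\Omega$ be the interior of the support of $f$.

We have $H_0\ge\Phi_0$ pointwise, and $\int H_0=\int\Phi_0$ by Lemma~\ref{l:local}. So $H_0=\Phi_0$. For $u\in\alpha\Omega$ this means that
\[
\gamma_1\varphi(u/\gamma_1)+\gamma_2\varphi(u/\gamma_2)=\alpha\varphi(u/\alpha)+\beta\varphi(u/\beta).
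\]
The convex function $t\mapsto t\varphi(u/t)$ is therefore affine on $[\alpha,\beta]$, so $\varphi$ is affine on the segment $[u/\beta,u/\alpha]$. These segments overlap along each ray. Hence $\varphi=\varphi(0)+N$ on $\Omega$ for some seminorm $N$.

Let $s\in\beta\Omega$. In the interior of its support, which contains the origin, $\Phi_s$ is a multiple of $\exp(-N(x)/\alpha-N(s-x)/\beta)$. Moreover,
\[
\frac{N(x)}\alpha+\frac{N(s-x)}\beta\ge\frac{N(s)}\beta+\Big(\frac1\alpha-\frac1\beta\Big)N(x),
\]
with equality at $x=0$. The center of symmetry $m$ of $\Phi_s$ is an interior maximum point, so $N(m)=0$. For small $\varepsilon>0$, the identity $\Phi_s(m+\varepsilon s)=\Phi_s(m-\varepsilon s)$ now gives $(1-\varepsilon)N(s)=(1+\varepsilon)N(s)$. Hence $N=0$.

So $f$ is a multiple of the indicator of a convex body $K$. By Lemmas~\ref{l:local} and~\ref{l:par}, $K$ is a parallelotope.
\end{proof}

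\subsection{An application to log-concave measures}
A log-concave measure satisfies $\mu(K)^2\ge\mu(tK)\mu((2-t)K)$ for convex $K$. The same lower bound holds if we count only the pairs of points of $K$ that are close to each other.

\begin{corollary}
Let $\mu$ be a measure with a log-concave density, let $K$ be a convex body, and let $0<t<1$. Then
\[
(\mu\otimes\mu)\big(\{(u,w)\in K\times K:\ u-w\in tDK\}\big)\ge\mu(tK)\,\mu((2-t)K).
\]
\end{corollary}

\begin{proof}
Let $\phi$ be the upper semi-continuous version of the density, and assume that the right-hand side is positive. Apply Lemma~\ref{l:local} with $\lambda=1/2$, $F=\phi\chi_{tK}$, $G=\phi\chi_{(2-t)K}$ and
\[
H(u,w)=\phi(u)\phi(w)\,\chi_K(u)\chi_K(w)\,\chi_{tDK}(u-w).
\]
Condition \eqref{e:hyp} holds because $u=(x+y')/2$, $w=(y+x')/2$ and $u-w=x-x'$.
\end{proof}

\section{Applications to Convex Geometry}\label{s:geom}
\subsection{Cross covariograms}
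We first prove the inequality whose extremizers are the simplices.

\begin{proof}[Proof of Theorem~\ref{t:simplex}]
For $0\le t<b$, set
\[
K_t(x)=(a-t)K\cap\big(x+(b-t)K\big),\qquad\gamma_t(x)=\big(\vol(K_t(x))/\vol(K)\big)^{1/n}.
\]
Convexity gives $K_t(x)+tK\subseteq K_0(x)$. The Brunn--Minkowski inequality then yields
\begin{equation}\label{e:bm}
\gamma_t(x)\le(\gamma_0(x)-t)_+ .
\end{equation}
Since $\gamma_0\le b$, we have
\[
B(n+1,nr-n)\,\gamma_0(x)^{nr}=\int_0^b(\gamma_0(x)-t)_+^n\,t^{nr-n-1}dt\ge\int_0^b\gamma_t(x)^n\,t^{nr-n-1}dt .
\]
Now integrate in $x$, using $\int\gamma_t^n=(a-t)^n(b-t)^n\vol(K)$. This proves the inequality.

For the simplex $\{y\in[0,\infty)^n:\sum y_i\le1\}$, the set $K_t(x)$ is empty or a homothet of $K$, and
\[
\gamma_t(x)=\Big(\min\Big(a,\ b+\sum_i x_i\Big)-\sum_i(x_i)_+-t\Big)_+ .
\]
So equality holds in \eqref{e:bm}, and hence in the theorem.

Conversely, assume equality. By continuity, equality holds in \eqref{e:bm} for all $x$ and $t$. By the equality conditions of the Brunn--Minkowski inequality, $K_t(x)$ is homothetic to $K$ whenever $t>0$ and $K_t(x)$ has interior points. If $a=b$, this property characterizes simplices \cite{RS}.

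Suppose that $a>b$. After rescaling, $K\cap(x+\rho K)$ is homothetic to $K$ whenever $\rho>a/b$ and this set has interior points. Let $e$ be a regular point with normal $\nu$, and let $w\in\operatorname{int}K$. Take $x=w-\rho e$ and let $\rho\to\infty$. We find that
\[
K'=K\cap\{y:\langle y,\nu\rangle\le\langle w,\nu\rangle\}
\]
is homothetic to $K$, say $K'=\tau K+(1-\tau)y_0$ with $\tau<1$. In terms of the affine functions $\ell_u(y)=h_K(u)-\langle y,u\rangle$, this says
\[
h_{K'}(u)=h_K(u)-(1-\tau)\ell_u(y_0).
\]
In particular, $\ell_\nu(y_0)>0$.

Take finitely many regular normals $u\ne\nu$, each with a regular point. None of these points lies in the supporting hyperplane with normal $\nu$, so they all belong to $K'$ when $w$ is close enough to $e$. Then $\ell_u(y_0)=0$ for each of these $u$. Thus the functions $\ell_u$, indexed by the regular normals, are linearly independent. There are at most $n+1$ of them, so $K$ is a simplex.
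\end{proof}

\subsection{The reverse Riesz inequality}
\begin{proof}[Proof of Theorem~\ref{t:riesz}]
Apply Proposition~\ref{p:tri} with $f=\chi_K$ and $\omega=\chi_{(1-\lambda)K-\lambda K}$. Both sides of the inequality transform in the same way under affine maps, so the hexagon computation in the proof of Theorem~\ref{t:even} gives equality for all parallelotopes. Conversely, if equality holds, then Lemma~\ref{l:local} shows that $K$ satisfies the hypothesis of Lemma~\ref{l:par}.
\end{proof}

For symmetric bodies we obtain a two-sided statement.

\begin{corollary}
Let $\phi_1,\phi_2,\phi_3:[0,\infty)\to[0,\infty)$ be non-increasing. Among symmetric convex bodies $K$ of given volume, the quantity
\[
\iint\phi_1(\|x\|_K)\,\phi_2(\|y\|_K)\,\phi_3(\|x-y\|_K)\,dx\,dy
\]
is minimized by parallelotopes and maximized by ellipsoids.
\end{corollary}

\begin{proof}
The maximum is given by Riesz's inequality. For the minimum, the layer cake formula reduces us to $\phi_j=\chi_{[0,\rho_j]}$. If $\rho_1,\rho_2,\rho_3$ satisfy the strict triangle inequalities, they can be written as $a+c$, $b+c$, $a+b$, and Theorem~\ref{t:riesz} applies. Otherwise one of the three constraints follows from the other two, and the integral depends only on $\vol(K)$.
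\end{proof}

\subsection{Radial mean bodies of symmetric convex bodies}
From now on $p>-1$ is a free parameter. For $x\in K$ and $\theta\in\s^{n-1}$, let $\rho_K(x,\theta)=\max\{t:x-t\theta\in K\}$. The radial mean body $R_pK$ of Gardner and Zhang \cite{GZ} has as its radial function $\rho_{R_pK}(\theta)$ the $p$th mean of $\rho_K(\cdot,\theta)$ over $K$. Langharst \cite{La} recently showed that $R_pK$ is convex for all $p>-1$.

We compare $R_pK$ with $DK$ through the normalized dual mixed volume
\[
M_p(K)=\left(\frac1{n\vol(DK)}\int_{\s^{n-1}}\rho_{R_pK}(\theta)^p\,\rho_{DK}(\theta)^{n-p}\,d\theta\right)^{1/p},
\]
where $M_0$ is defined by continuity. The inclusions of Gardner and Zhang give $M_p(K)\ge\binom{n+p}{n}^{-1/p}$, with equality only for simplices. We now find the sharp bound for symmetric bodies. It is a companion to the sharp Zhang inequality for symmetric bodies of Li and Huang \cite{LH}, although our result concerns a dual mixed volume rather than the volume itself.

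\begin{theorem}[A Berwald-type inequality for symmetric bodies]\label{t:radial}
Let $K$ be a symmetric convex body and let $Q$ be a symmetric cube. Then
\[
M_p(K)\ge M_p(Q)\quad\text{for }-1<p<n,\qquad M_p(K)\le M_p(Q)\quad\text{for }p>n .
\]
For each such $p$, equality holds if, and only if, $K$ is a parallelotope.
\end{theorem}

\begin{proof}
Let $X$ and $Y$ be uniform in $K$, let $\Theta\in\s^{n-1}$ have density $\rho_{DK}^n/(n\vol(DK))$, and take the three to be independent. Then $M_p(K)$ is the $p$th mean of the random variable $R=\rho_K(X,\Theta)/\rho_{DK}(\Theta)\in[0,1]$. Its distribution is given by
\[
G_K(t):=\mathbb P(R\ge t)=\frac{\mathbb E\,g_K\big(t\rho_{DK}(\Theta)\Theta\big)}{\vol(K)} .
\]
Polar coordinates and $\vol(DK)=2^n\vol(K)$ give
\[
\int_0^tG_K(u)\,nu^{n-1}du=2^{-n}\,\mathbb P\big(\|X-Y\|_{DK}\le t\big).
\]
In particular, $G_Q(t)=(1-t)(1-t/2)^{n-1}$. Set
\[
E(t)=\int_0^t\big(G_K(u)-G_Q(u)\big)\,nu^{n-1}du .
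\]
Then $E(1)=0$. By Corollary~\ref{c:dist}, $E>0$ on $(0,1)$ unless $K$ is a parallelotope, in which case $E=0$.

The $1/n$-concavity of $g_K$ gives $(1-t)^n\le G_K(t)\le1$, so $E(t)=O(t^{n+1})$ as $t\to0$. For $p\ne0$, the layer cake formula and integration by parts now yield
\[
\frac{M_p(K)^p-M_p(Q)^p}{p}=\int_0^1\big(G_K(t)-G_Q(t)\big)\,t^{p-1}dt=\frac{n-p}{n}\int_0^1E(t)\,t^{p-n-1}dt .
\]
For $p=0$ the same identity holds with $\log M_0(K)-\log M_0(Q)$ on the left. Since $x\mapsto x^p/p$ and $x\mapsto\log x$ are increasing, the theorem follows.
\end{proof}

The range $p\in(-1,0)$ describes anisotropic fractional perimeters \cite{Lu}. Among convex bodies, a unit ball has the following sharp upper bound on its perimeter measured in its own norm.

\begin{corollary}[A reverse fractional isoperimetric inequality]
Let $0<s<1$. Among symmetric convex bodies of given volume, the fractional perimeter
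\[
P_s(K,K)=\int_K\int_{\R^n\setminus K}\frac{dx\,dy}{\|x-y\|_K^{n+s}}
\]
is maximized precisely by the parallelotopes.
\end{corollary}

\begin{proof}
In polar coordinates,
\[
P_s(K,K)=\int_{\R^n}\frac{\vol(K)-g_K(z)}{\|z\|_K^{n+s}}\,dz=\frac{n}{s\,2^s}\,\vol(K)^2\,M_{-s}(K)^{-s}.
\]
Apply Theorem~\ref{t:radial} with $p=-s$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AT} Aliprantis, C. D. and Tourky, R. \emph{Cones and Duality}. Amer. Math. Soc., 2007.
\bibitem{AGJV} Alonso-Guti\'errez, D., Gonz\'alez Merino, B., Jim\'enez, C. H. and Villa, R. Rogers--Shephard inequality for log-concave functions. \emph{J. Funct. Anal.} 271 (2016).
\bibitem{ABV} Arias-de-Reyna, J., Ball, K. and Villa, R. Concentration of the distances in finite dimensional normed spaces. \emph{Mathematika} 45 (1998).
\bibitem{AEFO} Artstein-Avidan, S., Einhorn, K., Florentin, D. I. and Ostrover, Y. On Godbersen's conjecture. \emph{Geom. Dedicata} 178 (2015).
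\bibitem{Bec} Beckner, W. Inequalities in Fourier analysis. \emph{Ann. of Math.} 102 (1975).
\bibitem{Ber} Berwald, L. Verallgemeinerung eines Mittelwertsatzes von J. Favard f\"ur positive konkave Funktionen. \emph{Acta Math.} 79 (1947).
\bibitem{BM} Bobkov, S. and Madiman, M. Reverse Brunn--Minkowski and reverse entropy power inequalities for convex measures. \emph{J. Funct. Anal.} 262 (2012).
\bibitem{Bor} Borell, C. Complements of Lyapunov's inequality. \emph{Math. Ann.} 205 (1973).
\bibitem{BL} Brascamp, H. J. and Lieb, E. H. Best constants in Young's inequality, its converse, and its generalization to more than three functions. \emph{Adv. Math.} 20 (1976).
\bibitem{Col} Colesanti, A. Functional inequalities related to the Rogers--Shephard inequality. \emph{Mathematika} 53 (2006).
\bibitem{Du} Dubuc, S. Crit\`eres de convexit\'e et in\'egalit\'es int\'egrales. \emph{Ann. Inst. Fourier} 27 (1977).
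\bibitem{GZ} Gardner, R. J. and Zhang, G. Affine inequalities and radial mean bodies. \emph{Amer. J. Math.} 120 (1998).
\bibitem{KM} Klartag, B. and Milman, V. Geometry of log-concave functions and measures. \emph{Geom. Dedicata} 112 (2005).
\bibitem{KoM} Kotrbat\'y, J. and Mouamine, M. A. Godbersen's conjecture and the $L_p$-Rogers--Shephard inequality. arXiv:2607.20387 (2026).
\bibitem{La} Langharst, D. Convexity of radial mean bodies via an extension of Ball's bodies. arXiv:2603.14134 (2026).
\bibitem{LP} Langharst, D. and Putterman, E. Weighted Berwald's inequality. arXiv preprint (2022).
\bibitem{LH} Li, A.-J. and Huang, Q. A sharp Zhang projection inequality for centrally symmetric convex bodies. arXiv:2612.00606 (2026).
\bibitem{Lu} Ludwig, M. Anisotropic fractional perimeters. \emph{J. Differential Geom.} 96 (2014).
\bibitem{MT} Melbourne, J. and Tkocz, T. Reversal of R\'enyi entropy inequalities under log-concavity. \emph{IEEE Trans. Inform. Theory} 67 (2021).
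\bibitem{NT} Nakamura, S. and Tsuji, H. A generalized Legendre duality and Gaussian saturation. arXiv preprint (2024).
\bibitem{Ri} Riesz, F. Sur une in\'egalit\'e int\'egrale. \emph{J. London Math. Soc.} 5 (1930).
\bibitem{RS} Rogers, C. A. and Shephard, G. C. The difference body of a convex body. \emph{Arch. Math.} 8 (1957).
\bibitem{SSZ} Schechtman, G., Schlumprecht, Th. and Zinn, J. On the Gaussian measure of the intersection. \emph{Ann. Probab.} 26 (1998).
\bibitem{Sch} Schneider, R. \emph{Convex Bodies: The Brunn--Minkowski Theory}. 2nd ed., Cambridge Univ. Press, 2014.
\bibitem{So} Soltan, V. Pairs of convex bodies with centrally symmetric intersections of translates. \emph{Discrete Comput. Geom.} 33 (2005).
\bibitem{Zh} Zhang, G. Restricted chord projection and affine inequalities. \emph{Geom. Dedicata} 39 (1991).
\end{thebibliography}
\end{document}
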